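\documentclass[reqno]{amsart}

\usepackage{cite,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\newcommand{\mac}[1]{|#1|_\infty^-}
\newcommand{\km}{k_\infty^-}
\newcommand{\Pa}{\mathcal P}

\title[The Macaev modulus is an entropy]{Voiculescu's modulus for the Macaev ideal is an entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Voiculescu's perturbation entropy of an ergodic probability-preserving transformation equals its Kolmogorov--Sinai entropy.
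This answers a question of Voiculescu, who had compared the two up to constants.
We compute the perturbation entropy of nonsingular transformations as well.
We also prove that the Macaev quasicentral modulus of the regular representation of any finitely generated group equals the exponential growth rate of the group.
The estimates are obtained from Schatten moments whose exponents tend to $1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\tau$ be a finite set of bounded operators on a separable Hilbert space. Voiculescu's quasicentral modulus measures how nearly a finite rank approximation of the identity can commute with $\tau$ in the norm of a given ideal. It is the obstruction in his theory of normed ideal perturbations \cite{V79,V90}. We are concerned with the Macaev ideal, whose norm is
\[
  \mac{X}=\sum_{j\ge1}\frac{s_j(X)}{j}
\]
and whose dual is the logarithmic Marcinkiewicz ideal. The corresponding modulus is denoted by $\km(\tau)$; see Definition~\ref{def:modulus}.

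Voiculescu discovered that $\km$ is related to entropy. Let $\theta$ be an invertible nonsingular transformation of a probability space $(\Omega,\mu)$, and let $U_\theta$ be its Koopman unitary on $L_2(\Omega,\mu)$. The \emph{perturbation entropy} of $\theta$ is
\begin{equation}\label{eq:HP}
  H_P(\theta)=\sup_\phi\km(\phi\cup\{U_\theta\}),
\end{equation}
where $\phi$ runs over finite sets of operators of multiplication by functions taking finitely many values. For ergodic measure-preserving $\theta$ with Kolmogorov--Sinai entropy $h_\mu(\theta)$, he proved that
\[
  c_1h_\mu(\theta)\le H_P(\theta)\le c_2h_\mu(\theta)
\]
with universal constants $c_1,c_2>0$. For Bernoulli shifts he proved that $H_P(\theta)=\gamma h_\mu(\theta)$ with an undetermined universal constant $\gamma$; see \cite{V91a,V91b}. He left open whether this proportionality holds in general, and what $H_P$ measures when there is no invariant probability measure. We refer to the survey \cite{Vs}, which also reports a partial result of L.~Bowen in the direction that only the values $0$ and $\infty$ occur in the latter case. To our knowledge, both questions have remained open.

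Our upper bound for $H_P$ is phrased in terms of a seminorm modelled on one of Huang \cite{Hu}. He defined a functional on the logarithmic Marcinkiewicz space as an upper limit of normalized $L^{p_n}$-moments at scales $T_n$, where $p_n\uparrow1$. Two of its features have counterparts here. First, the constants in the quasi-triangle inequalities tend to $1$, so the limit is a seminorm and its kernel is a linear space. Second, if $1-p_n$ is of order $(\log T_n)^{-1/2}$, then the moment ignores mass located at scales logarithmically smaller than $T_n$. Huang used these facts to separate logarithmic from Hardy--Littlewood submajorization. We take $T_n=e^{hn}$ and apply such a seminorm to the successive pinchings of a state. A large kernel then yields an approximate unit showing that the modulus is at most $h$. The matching lower bound uses the reflected exponents $q_n\downarrow1$, in the spirit of \cite{CRSS}, together with Voiculescu's method of pairing commutators with a telescoping series in the dual ideal \cite{V90,V91a,V93}.

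Our first result answers both questions and shows that $\gamma=1$.

\begin{theorem}\label{thm:main}
Let $\theta$ be an invertible nonsingular transformation of a standard non-atomic probability space $(\Omega,\mu)$.
\begin{enumerate}
\item If $\theta$ preserves $\mu$ and is ergodic, then
\[
  H_P(\theta)=h_\mu(\theta).
\]
\item More generally, if $\theta$ preserves a probability measure equivalent to $\mu$, with ergodic components $\mu_x$, then
\[
  H_P(\theta)=\esssup_{x\in\Omega}h_{\mu_x}(\theta).
\]
\item If $\theta$ preserves no probability measure equivalent to $\mu$, then $H_P(\theta)=\infty$.
\end{enumerate}
\end{theorem}

The criterion behind this theorem also applies to noncommutative systems; see Corollary~\ref{cor:bernoulli}.

The second result concerns a group $G$ with a finite generating set $S$ and left regular representation $\lambda$. Let $v(G,S)=\lim_n\frac1n\log\#\{g:|g|\le n\}$, where $|g|$ is the word length with respect to $S\cup S^{-1}$. Voiculescu proved that $\km(\lambda(S))$ vanishes for groups of subexponential growth, and that it is positive if $G$ carries a finitely supported random walk of positive entropy \cite{V93} or is not supramenable \cite{V19}. This left undecided exactly which groups have vanishing modulus.

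Okayasu \cite{O04,O06} proved that $\km(\lambda(S))\le v(G,S)$, with equality for free groups and for certain other hyperbolic groups. He also bounded the modulus of the creation operators of a subshift by its topological entropy. He obtained equality under a summability hypothesis on the exceptional sets in the Shannon--McMillan--Breiman theorem. We show that both equalities always hold.

\begin{theorem}\label{thm:main2}
\leavevmode
\begin{enumerate}
\item For every group $G$ and every finite generating set $S$,
\[
  \km(\lambda(S))=v(G,S).
\]
In particular, $\km(\lambda(S))=0$ if and only if $G$ has subexponential growth.
\item Let $L$ be the language of a subshift over a finite alphabet $\Sigma$. For $s\in\Sigma$, define $T_s$ on $\ell_2(L)$ by $T_se_w=e_{sw}$ if $sw\in L$, and $T_se_w=0$ otherwise. Then $\km(\{T_s:s\in\Sigma\})$ equals the topological entropy of the subshift.
\end{enumerate}
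\end{theorem}

Consequently, the question whether every finitely generated supramenable group has vanishing modulus is equivalent to Rosenblatt's question \cite{Ro} whether every such group has subexponential growth. We do not decide that question.

\section{Preliminaries}

For a compact operator $X$, let $s_1(X)\ge s_2(X)\ge\dots$ be its singular values, and let $\|X\|_p$ be its Schatten (quasi-)norm. We write $\xi\otimes\xi$ for the operator $\langle\cdot,\xi\rangle\xi$. Logarithms are natural. Put
\[
  K_m(X)=\sum_{j\le m}s_j(X),\qquad \psi(m)=\sum_{j\le m}\frac1j\le1+\log m.
\]
The Macaev norm satisfies $\mac{VXW}\le\|V\|_\infty\mac{X}\|W\|_\infty$; see \cite{GK}. If $R\ge1$ and $\rank X\le R$, then
\begin{equation}\label{eq:rank}
  \mac{X}\le(1+\log R)\|X\|_\infty.
\end{equation}
For $X$ of finite rank, summation by parts gives
\[
  |\Tr(XY)|\le\sum_js_j(X)s_j(Y)=\sum_m\bigl(s_m(X)-s_{m+1}(X)\bigr)K_m(Y)
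\]
and $\mac{X}=\sum_m(s_m(X)-s_{m+1}(X))\psi(m)$. Hence, for any compact operators $Y_n$,
\begin{equation}\label{eq:duality}
  \sum_n|\Tr(XY_n)|\le\mac{X}\,\sup_{m\ge1}\frac1{\psi(m)}\sum_nK_m(Y_n).
\end{equation}

For $0<p\le1$ we have $\|X+Y\|_p^p\le\|X\|_p^p+\|Y\|_p^p$ \cite{Mc}, and therefore
\begin{equation}\label{eq:quasi}
  \|X_1+\dots+X_r\|_p\le r^{1/p-1}\bigl(\|X_1\|_p+\dots+\|X_r\|_p\bigr).
\end{equation}
If $Y\ge0$, $\Tr Y\le1$ and $0<\delta\le\frac12$, then H\"older's inequality gives
\begin{equation}\label{eq:holder}
  \|Y\|_{1/(1+\delta)}\le(\rank Y)^\delta,\qquad
  \|Y\|_{1/(1-\delta)}\le\|Y\|_2^{2\delta}\le\|Y\|_\infty^\delta.
\end{equation}

\begin{definition}\cite{V79}\label{def:modulus}
Let $\mathcal R$ be the set of finite rank operators $A$ with $0\le A\le1$. For a finite set $\tau$ of bounded operators,
\[
  \km(\tau)=\sup_P\ \inf_{A\in\mathcal R,\ A\ge P}\ \max_{T\in\tau}\mac{[A,T]},
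\]
where $P$ runs over the finite rank projections. This is the lower limit along the directed set $\mathcal R$.
\end{definition}

An \emph{approximate unit} will mean a sequence in $\mathcal R$ converging strongly to $1$. The next lemma is standard; compare \cite{V90}.

\begin{lemma}\label{lem:sequences}
Every approximate unit $(A_i)$ satisfies
\[
  \km(\tau)\le\liminf_{i\to\infty}\max_{T\in\tau}\mac{[A_i,T]},
\]
and there is an approximate unit for which $\max_{T\in\tau}\mac{[A_i,T]}\to\km(\tau)$.
\end{lemma}

\begin{proof}
Given $P$, put $A_i'=P+(1-P)A_i(1-P)$. Then $P\le A_i'\in\mathcal R$. The operator $A_i'-A_i$ has rank at most $2\rank P$ and tends to $0$ in norm, so it tends to $0$ in the Macaev norm. This proves the inequality. For the second assertion, take finite rank projections $P_i\uparrow1$ and choose $A_i\ge P_i$ within $1/i$ of the infimum in the definition.
\end{proof}

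For a finite partition $\Pa$ of $\Omega$ and a finite interval $J\subset\mathbb Z$, put $\Pa_J=\bigvee_{j\in J}\theta^{-j}\Pa$, and let $\Pa_J(x)$ be the atom containing $x$. Besides Birkhoff's theorem, we use three classical facts.

\begin{enumerate}
\item[(E1)] (Shannon--McMillan--Breiman; see \cite{Do}.) Suppose that $\theta$, not necessarily invertible, preserves $\mu$ and has ergodic components $\mu_x$. Then
\[
  -\frac1n\log\mu(\Pa_{[0,n)}(x))\longrightarrow h_{\mu_x}(\theta,\Pa)\qquad\text{for almost every }x.
\]
If $\theta$ is invertible, the same holds with $[-n,0)$ in place of $[0,n)$.
\item[(E2)] (The variational principle; see \cite[Chapter~8]{Wa}.) The topological entropy of a one-sided subshift is the supremum of the entropies of its ergodic invariant probability measures.
\item[(E3)] (Hajian--Kakutani \cite{HK}.) If an invertible nonsingular transformation $\theta$ has no equivalent finite invariant measure, then there are a set $W$ of positive measure and integers $0\le n_1<n_2<\dots$ such that the sets $\theta^{n_i}W$ are pairwise disjoint.
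\end{enumerate}

\section{Proofs of the main results}

\subsection{Construction of the moment seminorms}
For $n\ge1$, set
\begin{equation}\label{eq:parameters}
  \delta_n=\frac1{\sqrt n},\qquad \frac1{p_n}=1+\delta_n,\qquad \frac1{q_n}=1-\delta_n.
\end{equation}
A state that is uniformly distributed on $e^{hn}$ dimensions has $p_n$-moment $e^{h\sqrt n}$ and $q_n$-moment $e^{-h\sqrt n}$. This explains the normalizations below.

Let $U$ be a unitary and $B$ a finite-dimensional unital $*$-algebra of operators. We assume that the algebras $B_j=U^{-j}BU^j$, $j\in\mathbb Z$, commute with one another; $B$ itself need not be commutative. Put
\[
  k(U,B)=\sup\{\km(\phi\cup\{U\}):\ \phi\subset B\text{ finite}\}.
\]
Fix a finite group $\Gamma$ of unitaries spanning $B$, for instance the product of the groups of signed permutation matrices in the simple summands of $B$. Define
\[
  E_j(X)=\frac1{\#\Gamma}\sum_{u\in U^{-j}\Gamma U^j}uXu^*,\qquad E_J=\prod_{j\in J}E_j.
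\]
The maps $E_j$ commute. Each $E_J$ is positive, unital and trace preserving, and $\Tr(E_J(X)Y)=\Tr(XE_J(Y))$ for trace class $Y$. It projects onto the commutant of $\bigcup_{j\in J}B_j$. Moreover,
\begin{equation}\label{eq:covariance}
  E_J(U^{-j}XU^j)=U^{-j}E_{J-j}(X)U^j.
\end{equation}

For $h>0$ and a finite rank operator $\rho$, put
\begin{equation}\label{eq:Phi}
  \Phi_h(\rho)=\limsup_{n\to\infty}\,e^{-h\sqrt n}\max_{0\le j<n}\bigl\|E_{[-j,n-j)}(\rho)\bigr\|_{p_n}\in[0,\infty].
\end{equation}
This is the analogue of the seminorm of \cite{Hu}.

\begin{proposition}\label{prop:upper}
The functional $\Phi_h$ is a seminorm with values in $[0,\infty]$. If the vectors $\xi$ with $\Phi_h(\xi\otimes\xi)=0$ span a dense subspace, then
\[
  k(U,B)\le h.
\]
\end{proposition}

\begin{proof}
Homogeneity is clear. By \eqref{eq:quasi}, the $n$-th term in \eqref{eq:Phi} is subadditive up to the factor $2^{\delta_n}$, which tends to $1$. Hence $\Phi_h$ is subadditive.

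Choose unit vectors $\xi_1,\xi_2,\dots$ with dense span such that $\Phi_h(\xi_i\otimes\xi_i)=0$ for all $i$. Fix $l$ and put $\rho=\frac1l\sum_{i\le l}\xi_i\otimes\xi_i$. Then $\Tr\rho=1$ and $\Phi_h(\rho)=0$. Define
\[
  Y_n=\frac1n\sum_{j=0}^{n-1}E_{[0,n)}(U^{-j}\rho U^j).
\]
By \eqref{eq:quasi} and \eqref{eq:covariance},
\[
  \|Y_n\|_{p_n}\le n^{\delta_n}\max_{0\le j<n}\bigl\|E_{[-j,n-j)}(\rho)\bigr\|_{p_n}.
\]
Since $n^{\delta_n}\to1$, it follows that
\begin{equation}\label{eq:Ysmall}
  e^{-h\sqrt n}\|Y_n\|_{p_n}\longrightarrow0\qquad\text{as }n\to\infty.
\end{equation}

Let $Q_n$ be the spectral projection of $Y_n$ for the interval $(e^{-hn},\infty)$. It commutes with $B_0,\dots,B_{n-1}$, and $\rank Q_n\le e^{hn}$ because $\Tr Y_n=1$. Since $1-p_n=p_n\delta_n$ and $p_n\ge\frac12$, we obtain from \eqref{eq:Ysmall} that
\begin{equation}\label{eq:tail}
  \Tr((1-Q_n)Y_n)\le e^{-hn(1-p_n)}\|Y_n\|_{p_n}^{p_n}
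  =\bigl(e^{-h\sqrt n}\|Y_n\|_{p_n}\bigr)^{p_n}\longrightarrow0.
\end{equation}

Now put
\[
  A_n=\frac1n\sum_{j=0}^{n-1}U^jQ_nU^{-j}\in\mathcal R.
\]
The $j$-th summand commutes with $U^jB_jU^{-j}=B$, so $A_n$ commutes with $B$. Since $E_{[0,n)}(Q_n)=Q_n$, we have
\[
  \Tr((1-A_n)\rho)=\Tr((1-Q_n)Y_n)\longrightarrow0.
\]
In particular, $\|(1-A_n)\xi_i\|^2\le\langle(1-A_n)\xi_i,\xi_i\rangle\to0$ for $i\le l$. Finally,
\[
  UA_nU^*-A_n=\frac1n\bigl(U^nQ_nU^{-n}-Q_n\bigr)
\]
has norm at most $1/n$ and rank at most $2e^{hn}$. Thus \eqref{eq:rank} gives
\[
  \mac{[A_n,U]}\le h+\frac{1+\log2}{n}.
\]
Choosing $n$ large enough for each $l$, we obtain an approximate unit that commutes with $B$ and whose commutators with $U$ have upper limit at most $h$ in the Macaev norm. Lemma~\ref{lem:sequences} completes the proof.
\end{proof}

For the opposite estimate we use the exponents $q_n$.

\begin{lemma}\label{lem:pairing}
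Let $h>0$ and $\nu\ge0$. Let $Y_0,Y_1,\dots$ be positive trace class operators such that
\begin{equation}\label{eq:hypothesis}
  \limsup_{N\to\infty}\frac1N\sum_{n<N}\Tr Y_n\le\nu,
  \qquad
  C:=\sup_{n\ge1}e^{h\sqrt n}\|Y_n\|_{q_n}<\infty.
\end{equation}
If finite rank operators $X_i$ converge weakly to $0$ and $\limsup_i\mac{X_i}\le c<\infty$, then
\[
  \limsup_{i\to\infty}\sum_{n\ge0}|\Tr(X_iY_n)|\le\frac{c\nu}{h}.
\]
\end{lemma}

\begin{proof}
Fix $0<h'<h$. If $n>(\log m)/h'$, then H\"older's inequality gives
\[
  K_m(Y_n)\le m^{\delta_n}\|Y_n\|_{q_n}
  \le C\exp\Bigl(\frac{\log m-hn}{\sqrt n}\Bigr)
  \le Ce^{-(h-h')\sqrt n}.
\]
Consequently,
\[
  \sum_{n\ge0}K_m(Y_n)\le\sum_{n\le(\log m)/h'}\Tr Y_n+C\sum_{n\ge1}e^{-(h-h')\sqrt n}<\infty.
\]
Divide by $\psi(m)$, let $m\to\infty$, and then let $h'\uparrow h$. This yields
\[
  \limsup_{m\to\infty}\frac1{\psi(m)}\sum_{n\ge0}K_m(Y_n)\le\frac\nu h.
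\]
Let $\varepsilon>0$. The last quotient exceeds $\nu/h+\varepsilon$ for only finitely many $m$, and the series converges for each of them. Hence there is $n_0$ such that
\[
  \sum_{n\ge n_0}K_m(Y_n)\le\Bigl(\frac\nu h+\varepsilon\Bigr)\psi(m)\qquad(m\ge1).
\]
By \eqref{eq:duality}, $\sum_{n\ge n_0}|\Tr(X_iY_n)|\le(\nu/h+\varepsilon)\mac{X_i}$. Each of the remaining $n_0$ terms tends to $0$ as $i\to\infty$, because $(X_i)$ is bounded and weakly null and $Y_n$ is trace class.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $h>0$. If there is a unit vector $\xi$ such that
\begin{equation}\label{eq:lowercondition}
  \limsup_{n\to\infty}e^{h\sqrt n}\bigl\|E_{[0,n)}(\xi\otimes\xi)\bigr\|_{q_n}<\infty,
\end{equation}
then $k(U,B)\ge h$.
\end{proposition}

\begin{proof}
We may assume that $c=k(U,B)$ is finite. Fix $t>0$ and apply Lemma~\ref{lem:sequences} to $t\Gamma\cup\{U\}$. We obtain an approximate unit $(A_i)$ with
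\[
  \limsup_i\mac{[A_i,U]}\le c,\qquad
  \limsup_i\mac{[A_i,u]}\le\frac ct\quad(u\in\Gamma).
\]
The finite rank operators
\[
  X_i=A_i-E_0(U^*A_iU)=\bigl(A_i-E_0(A_i)\bigr)+E_0(A_i-U^*A_iU)
\]
converge strongly to $0$, and $\limsup_i\mac{X_i}\le c(1+1/t)$.

Put $\rho_0=\xi\otimes\xi$ and $\rho_n=U^nE_{[0,n)}(\rho_0)U^{-n}$. By \eqref{eq:covariance}, $\rho_{n+1}=UE_0(\rho_n)U^*$. Therefore,
\[
  \Tr(X_i\rho_n)=\Tr(A_i\rho_n)-\Tr(A_i\rho_{n+1}).
\]
Since $\|\rho_n\|_\infty\le\|\rho_n\|_{q_n}\to0$ and $A_i$ has finite rank, summation over $n$ gives
\[
  \langle A_i\xi,\xi\rangle=\sum_{n\ge0}\Tr(X_i\rho_n).
\]
Lemma~\ref{lem:pairing} with $\nu=1$ now yields $1\le c(1+1/t)/h$. Let $t\to\infty$.
\end{proof}

We illustrate the two propositions on noncommutative Bernoulli shifts, where the moments can be computed directly. Let $D$ be a faithful density matrix on $\mathbb C^d$, and let $\zeta\in\mathbb C^d\otimes\mathbb C^d$ be a unit vector whose first marginal is $D$. On the infinite tensor product $\bigotimes_{\mathbb Z}(\mathbb C^d\otimes\mathbb C^d,\zeta)$, let $U$ be the shift and let $B$ be the copy of $M_d\otimes1$ at site $0$.

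\begin{corollary}\label{cor:bernoulli}
For this system, $k(U,B)=\log d-\Tr(D\log D)$.
\end{corollary}

\begin{proof}
Averaging $\zeta\otimes\zeta$ over $\Gamma$ gives $\sigma=d^{-1}1\otimes D'$, where $D'$ has the same eigenvalues as $D$. Put $h_0=-\Tr(\sigma\log\sigma)=\log d-\Tr(D\log D)$. Taylor's formula gives $\log\|\sigma\|_{1/(1+t)}=h_0t+O(t^2)$ as $t\to0$. Since $n\delta_n^2=1$,
\[
  \|\sigma\|_{p_n}^n=e^{h_0\sqrt n+O(1)},\qquad
  \|\sigma\|_{q_n}^n=e^{-h_0\sqrt n+O(1)}.
\]
The second formula is \eqref{eq:lowercondition} for the vacuum vector, with $h=h_0$.

Now let $\xi$ be a unit vector that agrees with the vacuum outside the sites $[-l,l]$, and let $J$ have length $n\ge4$. Then $E_J(\xi\otimes\xi)$ is the tensor product of a density matrix on these sites, at most $n$ copies of $\sigma$, and a rank one projection. By \eqref{eq:holder}, its $p_n$-moment is at most $d^{2(2l+1)\delta_n}\|\sigma\|_{p_n}^n$. Thus $\Phi_h(\xi\otimes\xi)=0$ for every $h>h_0$. Such vectors span a dense subspace, so Propositions~\ref{prop:upper} and~\ref{prop:lower} give the result.
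\end{proof}

This value is the Alicki--Fannes entropy of the shift \cite{AF}.

\subsection{First application: perturbation entropy}
We may assume that $\Omega$ is a conull Borel subset of $[0,1]$ and that $\theta$ is a Borel bijection of $\Omega$. Let $U=U_\theta$, with the convention that conjugation $X\mapsto U^{-1}XU$ takes multiplication by $f$ to multiplication by $f\circ\theta$. The opposite convention replaces $U$ by $U^*$ and does not change the modulus.

For a finite partition $\Pa$, let $B_\Pa$ be the algebra of multiplications by $\Pa$-measurable functions. Every set $\phi$ in \eqref{eq:HP} lies in some $B_\Pa$, so
\begin{equation}\label{eq:HPsup}
  H_P(\theta)=\sup_\Pa k(U,B_\Pa).
\end{equation}
For $B=B_\Pa$ we have
\begin{equation}\label{eq:pinching}
  E_J(\xi\otimes\xi)=\sum_{C\in\Pa_J}\chi_C\xi\otimes\chi_C\xi.
\end{equation}
The nonzero eigenvalues of this operator are the nonzero numbers among $\int_C|\xi|^2\,d\mu$, $C\in\Pa_J$.

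\begin{proposition}\label{prop:invariant}
If $\theta$ preserves $\mu$, then, for every finite partition $\Pa$,
\[
  k(U,B_\Pa)=\esssup_{x\in\Omega}h_{\mu_x}(\theta,\Pa).
\]
\end{proposition}

\begin{proof}
Denote the right-hand side by $h_0$, and let $h_0<h'<h$. For $c\ge1$, let $F_c$ be the set of $x$ such that
\[
  \mu(\Pa_{[0,n)}(x))\ge c^{-1}e^{-h'n}
  \quad\text{and}\quad
  \mu(\Pa_{[-n,0)}(x))\ge c^{-1}e^{-h'n}
  \qquad(n\ge0).
\]
By (E1), $\mu(F_c)\to1$ as $c\to\infty$. At most $ce^{h'j}$ atoms of $\Pa_{[-j,0)}$ and at most $ce^{h'(n-j)}$ atoms of $\Pa_{[0,n-j)}$ meet $F_c$. So at most $c^2e^{h'n}$ atoms of $\Pa_{[-j,n-j)}$ meet $F_c$. For a unit vector $\xi$ supported in $F_c$, \eqref{eq:pinching} and \eqref{eq:holder} give
\[
  \Phi_h(\xi\otimes\xi)\le\limsup_{n\to\infty}c^{2\delta_n}e^{-(h-h')\sqrt n}=0.
\]
Such vectors span a dense subspace. Proposition~\ref{prop:upper} gives $k(U,B_\Pa)\le h$, and hence $k(U,B_\Pa)\le h_0$.

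Now let $0<h<h_0$. By (E1), there is $c$ such that the set
\[
  F=\{x:\ \mu(\Pa_{[0,n)}(x))\le ce^{-hn}\text{ for all }n\ge0\}
\]
has positive measure. For $\xi=\mu(F)^{-1/2}\chi_F$, \eqref{eq:pinching} gives
\[
  \bigl\|E_{[0,n)}(\xi\otimes\xi)\bigr\|_\infty\le\frac{c}{\mu(F)}e^{-hn}.
\]
By \eqref{eq:holder}, condition \eqref{eq:lowercondition} holds. Therefore $k(U,B_\Pa)\ge h$.
\end{proof}

Without an invariant probability measure, we choose the partition at random. The estimate below is the familiar second moment method. That such transformations leave room to encode arbitrary information is also the idea behind Krengel's generator theorem \cite{Kr}.

\begin{proposition}\label{prop:singular}
Suppose that $\theta$ preserves no probability measure equivalent to $\mu$. Then, for every integer $N\ge2$, there is a finite partition $\Pa$ with
\[
  k(U,B_\Pa)\ge\tfrac14\log N.
\]
\end{proposition}

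\begin{proof}
Take $W$ and $(n_i)$ from (E3). After discarding an invariant null set, the sets $\theta^{n_i}W$ are exactly disjoint. For $x\in W$, put
\[
  V_n(x)=\{0\le j<n:\ \theta^jx\in W\},\qquad R_n=\max_{x\in W}\#V_n(x).
\]
The sets $V_n(x)+n_i$, $i\le l$, are disjoint subsets of $[0,n+n_l)$. Hence $R_n\le(n+n_l)/l$ for every $l$, and so $R_n=o(n)$. In particular, no point of $W$ is periodic, and
\[
  r_n:=\Bigl\lfloor\frac n{2R_n}\Bigr\rfloor\longrightarrow\infty.
\]
Define the \emph{age} of a point $y\in\bigcup_{j\ge0}\theta^jW$ to be the least $a\ge0$ with $\theta^{-a}y\in W$. For $x\in W$, at most $r_nR_n\le n/2$ of the points $\theta^jx$, $0\le j<n$, have age less than $r_n$.

Since $\mu$ is non-atomic, the $2n$ points
\begin{equation}\label{eq:points}
  \theta^jx,\quad\theta^jx'\qquad(0\le j<n)
\end{equation}
are distinct for almost every $(x,x')\in W\times W$. Choose $\varepsilon_n>0$ so small that the set $D_n\subset W\times W$ of pairs for which two of these points are at distance at most $\varepsilon_n$ satisfies
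\[
  (\mu\times\mu)(D_n)\le N^{-n}.
\]
For each $a\ge0$, only finitely many $n$ satisfy $r_n\le a$. Divide the set of points of age $a$ into finitely many Borel cells whose diameters are at most $\varepsilon_n$ for all these $n$. Colour all cells, of all ages, independently and uniformly with colours $1,\dots,N$. Give colour $1$ to the points that have no age. Let $\Pa$ be the resulting random partition into colours.

Fix $(x,x')\in(W\times W)\setminus D_n$. For at least $n/2$ indices $j<n$, the point $\theta^jx$ has age at least $r_n$, so its cell contains no other point of \eqref{eq:points}. Condition on the colours of all remaining cells. This fixes the colours of all the points $\theta^jx'$, $0\le j<n$. Hence $x$ and $x'$ lie in the same atom of $\Pa_{[0,n)}$ with probability at most $N^{-n/2}$. By Fubini's theorem,
\[
  \mathbb E\sum_{C\in\Pa_{[0,n)}}\mu(W\cap C)^2\le N^{-n/2}+N^{-n}\le2N^{-n/2}.
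\]
Multiplying by $N^{n/4}$ and summing over $n$, we find a colouring and a constant $c$ such that
\[
  \sum_{C\in\Pa_{[0,n)}}\mu(W\cap C)^2\le cN^{-n/4}\qquad(n\ge1).
\]
Let $\xi=\mu(W)^{-1/2}\chi_W$. By \eqref{eq:pinching} and \eqref{eq:holder}, for $n\ge4$,
\[
  \bigl\|E_{[0,n)}(\xi\otimes\xi)\bigr\|_{q_n}
  \le\bigl\|E_{[0,n)}(\xi\otimes\xi)\bigr\|_2^{2\delta_n}
  \le\Bigl(\frac{c}{\mu(W)^2}\Bigr)^{\delta_n}N^{-\sqrt n/4}.
\]
Thus Proposition~\ref{prop:lower} applies with $h=\frac14\log N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replacing $\mu$ by an equivalent measure conjugates $U_\theta$ by a unitary that intertwines the multiplication operators. So $H_P(\theta)$ depends only on the measure class, and in (2) we may assume that $\theta$ preserves $\mu$. By \eqref{eq:HPsup} and Proposition~\ref{prop:invariant},
\[
  H_P(\theta)=\sup_\Pa\,\esssup_{x\in\Omega}h_{\mu_x}(\theta,\Pa).
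\]
We always have $h_{\mu_x}(\theta,\Pa)\le h_{\mu_x}(\theta)$. Along the dyadic partitions of $[0,1]$, the left-hand side increases to the right-hand side for almost every $x$. This proves (2), of which (1) is a special case. Part (3) follows from \eqref{eq:HPsup} and Proposition~\ref{prop:singular}.
\end{proof}

\subsection{Second application: growth of groups and subshifts}
Let $\Sigma$ be a finite alphabet. Let $L$ be a nonempty set of finite words that is closed under taking subwords, including the empty word $\varnothing$. Write $L_n$ for the set of words of length $n$ in $L$, and put
\[
  v(L)=\lim_{n\to\infty}\frac1n\log\#(L_0\cup\dots\cup L_n).
\]
The limit exists by submultiplicativity.

The next proof follows Okayasu \cite{O04} in using a measure of large entropy. Conditioning on a set where (E1) holds uniformly, combined with Lemma~\ref{lem:pairing}, removes his summability hypothesis.

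\begin{proposition}\label{prop:language}
Let $(e_w)_{w\in L}$ be an orthonormal family. Let $T_s$, $s\in\Sigma$, be contractions such that $T_se_w=e_{sw}$ whenever $sw\in L$. Then
\[
  \km(\{T_s:s\in\Sigma\})\ge v(L).
\]
\end{proposition}

\begin{proof}
We may assume that $v(L)>0$ and that the modulus, which we denote by $c$, is finite. Let
\[
  Z=\{z\in\Sigma^{\mathbb N}:\ z_n\cdots z_1\in L\text{ for all }n\},\qquad
  Z_r=\{z_r\cdots z_1:\ z\in Z\}.
\]
The set $Z$ is closed and shift-invariant, and it is nonempty by K\"onig's lemma. By the same lemma, a word in $L_r\setminus Z_r$ has only finitely many left extensions in $L$. So there is $M=M(r)$ with the following property: if a subword of length $r$ of a word in $L$ is preceded by at least $M$ letters, then it belongs to $Z_r$. Cutting words into blocks of length $r$ from the right, we obtain
\[
  \#L_n\le(\#\Sigma)^{M+r}(\#Z_r)^{n/r}.
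\]
Thus $v(L)\le\frac1r\log\#Z_r$ for all $r$, and the topological entropy of $Z$ is at least $v(L)$.

Fix $0<h<v(L)$. By (E2), $Z$ carries an ergodic invariant probability measure $m$ of entropy greater than $h$. For a word $w$ of length $n$, write $[w]=\{z\in Z:z_n\cdots z_1=w\}$. By (E1), there are a constant $b$ and a set $F\subset Z$ with $m(F)>0$ such that
\[
  m([z_n\cdots z_1])\le be^{-hn}\qquad(z\in F,\ n\ge0).
\]
Let $m'=m(\,\cdot\cap F)/m(F)$, and define
\[
  Y_{n,s}=\sum_{w\in L_n}m'([sw])\,e_w\otimes e_w\qquad(n\ge0,\ s\in\Sigma).
\]
Then $\Tr Y_{n,s}=m'\{z:z_{n+1}=s\}\le1$ and $\|Y_{n,s}\|_\infty\le be^{-hn}/m(F)$. By Birkhoff's theorem and dominated convergence,
\[
  \frac1N\sum_{n<N}\Tr Y_{n,s}\longrightarrow\nu_s:=m([s])\qquad\text{as }N\to\infty.
\]
Together with \eqref{eq:holder}, this shows that $(Y_{n,s})_{n\ge0}$ satisfies \eqref{eq:hypothesis} with $\nu=\nu_s$.

By Lemma~\ref{lem:sequences}, there is an approximate unit $(A_i)$ with $\max_s\mac{[A_i,T_s]}\to c$. Put $X_{i,s}=T_s^*[T_s,A_i]$. These finite rank operators converge strongly to $0$, and $\limsup_i\mac{X_{i,s}}\le c$. If $sw\in L$, then $T_s^*T_se_w=e_w$, because $T_s$ is a contraction and $\|T_se_w\|=1$. Hence
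\[
  \langle X_{i,s}e_w,e_w\rangle=\langle A_ie_w,e_w\rangle-\langle A_ie_{sw},e_{sw}\rangle.
\]
Setting $a_{i,n}=\sum_{w\in L_n}m'([w])\langle A_ie_w,e_w\rangle$, we obtain
\[
  \sum_{s\in\Sigma}\Tr(X_{i,s}Y_{n,s})=a_{i,n}-a_{i,n+1}.
\]
Since $0\le a_{i,n}\le be^{-hn}\Tr(A_i)/m(F)\to0$ as $n\to\infty$, it follows that
\[
  \langle A_ie_\varnothing,e_\varnothing\rangle=\sum_{s\in\Sigma}\sum_{n\ge0}\Tr(X_{i,s}Y_{n,s}).
\]
Lemma~\ref{lem:pairing} yields $1\le\sum_sc\nu_s/h=c/h$. Let $h\uparrow v(L)$.
\end{proof}

For groups we apply this to lexicographically least geodesics. They were used by Lyons \cite{Ly}, building on Furstenberg \cite{Fu}, to relate growth to random walks.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
In part (1), put $\Sigma=S\cup S^{-1}$. For self-adjoint $A$ we have $[A,u^*]=-[A,u]^*$, so $\km(\lambda(S))=\km(\lambda(\Sigma))$. Order $\Sigma$. For each $g\in G$, select the lexicographically least among the shortest words representing $g$, and let $L$ be the set of selected words. A subword of a selected word is selected, since otherwise replacing it would give a shorter or lexicographically smaller representative. Moreover, $v(L)=v(G,S)$. Let $e_w\in\ell_2(G)$ be the point mass at the element represented by $w$, and put $T_s=\lambda(s)$. In part (2), $L$, $e_w$ and $T_s$ are given, and $v(L)$ is the topological entropy. In both cases Proposition~\ref{prop:language} shows that the modulus is at least $v(L)$.

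The reverse inequality is known \cite{O04}; we include the short argument. In both cases $(e_w)_{w\in L}$ is an orthonormal basis. Writing $|w|$ for the length of $w$, define an approximate unit by
\[
  A_ne_w=\max\{1-|w|/n,\,0\}\,e_w.
\]
Each $T_s$ maps distinct basis vectors to distinct basis vectors or to $0$, and changes length by at most $1$. So $[A_n,T_s]$ has norm at most $1/n$ and vanishes on $e_w$ when $|w|>n$. By \eqref{eq:rank},
\[
  \mac{[A_n,T_s]}\le\frac{1+\log\#(L_0\cup\dots\cup L_n)}{n}\longrightarrow v(L)
  \qquad\text{as }n\to\infty.
\]
By Lemma~\ref{lem:sequences}, the modulus is at most $v(L)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} R. Alicki and M. Fannes, \emph{Defining quantum dynamical entropy}, Lett. Math. Phys. \textbf{32} (1994), 75--82.

\bibitem{CRSS} A. Carey, A. Rennie, A. Sedaev, and F. Sukochev, \emph{The Dixmier trace and asymptotics of zeta functions}, J. Funct. Anal. \textbf{249} (2007), 253--283.

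\bibitem{Do} T. Downarowicz, \emph{Entropy in dynamical systems}, Cambridge University Press, 2011.

\bibitem{Fu} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory \textbf{1} (1967), 1--49.

\bibitem{GK} I. Gohberg and M. Kre\u{\i}n, \emph{Introduction to the theory of linear nonselfadjoint operators}, American Mathematical Society, 1969.

\bibitem{HK} A. Hajian and S. Kakutani, \emph{Weakly wandering sets and invariant measures}, Trans. Amer. Math. Soc. \textbf{110} (1964), 136--151.

\bibitem{Hu} J. Huang, \emph{A logarithmically monotone symmetric norm which is not fully symmetric}, arXiv:2609.20270 (2026).

\bibitem{Kr} U. Krengel, \emph{Transformations without finite invariant measure have finite strong generators}, Contributions to Ergodic Theory and Probability, Lecture Notes in Math. 160, Springer, 1970, 133--157.

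\bibitem{Ly} R. Lyons, \emph{Random walks and the growth of groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{320} (1995), 1361--1366.

\bibitem{Mc} C. McCarthy, \emph{$c_p$}, Israel J. Math. \textbf{5} (1967), 249--271.

\bibitem{O04} R. Okayasu, \emph{Entropy of subshifts and the Macaev norm}, J. Math. Soc. Japan \textbf{56} (2004), 177--191.

\bibitem{O06} R. Okayasu, \emph{Gromov hyperbolic groups and the Macaev norm}, Pacific J. Math. \textbf{223} (2006), 141--157.

\bibitem{Ro} J. Rosenblatt, \emph{Invariant measures and growth conditions}, Trans. Amer. Math. Soc. \textbf{193} (1974), 33--53.

\bibitem{V79} D. Voiculescu, \emph{Some results on norm-ideal perturbations of Hilbert space operators}, J. Operator Theory \textbf{2} (1979), 3--37.

\bibitem{V90} D. Voiculescu, \emph{On the existence of quasicentral approximate units relative to normed ideals. Part I}, J. Funct. Anal. \textbf{91} (1990), 1--36.

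\bibitem{V91a} D. Voiculescu, \emph{Entropy of dynamical systems and perturbations of operators}, Ergodic Theory Dynam. Systems \textbf{11} (1991), 779--786.

\bibitem{V91b} D. Voiculescu, \emph{Entropy of dynamical systems and perturbations of operators, II}, Houston J. Math. \textbf{17} (1991), 651--661.

\bibitem{V93} D. Voiculescu, \emph{Entropy of random walks on groups and the Macaev norm}, Proc. Amer. Math. Soc. \textbf{119} (1993), 971--977.

\bibitem{V19} D. Voiculescu, \emph{A remark about supramenability and the Macaev norm}, Groups Geom. Dyn. \textbf{13} (2019), 379--388.

\bibitem{Vs} D. Voiculescu, \emph{Commutants mod normed ideals}, Advances in Noncommutative Geometry, Springer, 2019, 585--606.

\bibitem{Wa} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.

\end{thebibliography}

\end{document}
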